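\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Frac}{Frac}

\title{On reduced Whitehead groups over function fields of curves over
complete discrete valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a complete discrete valued field with residue field $k$, $F$ an
extension of $K$ of transcendence degree one, and $\ell\neq\chr(k)$ a prime
with $\cd_\ell(k)\le 1$. This paper shows that $SK_1(A)$ is trivial for every
central simple $F$-algebra $A$ of $\ell$-primary index. This proves Suslin's
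conjecture on the vanishing of $SK_1$ in cohomological dimension $3$ over
function fields of $p$-adic curves, for all algebras of index prime to $p$.
When $k$ is a nonreal field of characteristic zero, it proves the conjecture
for all algebras over function fields of $K$-curves.
\end{abstract}

\section{Introduction}

Let $E$ be a field and $A$ a finite-dimensional central simple $E$-algebra,
with Schur index $\ind(A)$ and reduced norm $\Nrd$. Write $SL_1(A)$ for the
group of elements of reduced norm $1$, and $\cd_\ell(E)$ for the cohomological
$\ell$-dimension of $E$. The reduced Whitehead group $SK_1(A)$ is the kernel
of $\Nrd\colon K_1(A)\to E^*$. For a division algebra $D$ it equals
$SL_1(D)/[D^*,D^*]$. The following facts are classical (see
\cite[\S23]{Dr} for (a), \cite{Wa} for (b), and \cite[\S24]{Su2}, \cite{Ya}
for (c)):

\medskip
(1.1) (a) $SK_1(A)$ depends only on the Brauer class of $A$, is annihilated by
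$\ind(A)$, and is the direct product of the groups attached to the primary
components of $A$. It embeds in $SK_1(A\otimes_EE')$ if $[E':E]$ is finite and
prime to $\ind(A)$.

(b) $SK_1(A)=\{1\}$ if $\ind(A)$ is square-free.

(c) If $\ind(A)$ is a power of a prime $\ell\ne\chr(E)$ and $\cd_\ell(E)\le2$,
then $\Nrd(A^*)=E^*$ and $SK_1(A)=\{1\}$.

\medskip
Platonov \cite{Pl} found algebras with $SK_1(A)\neq\{1\}$ over fields of
cohomological dimension $4$. For the remaining dimension, Suslin \cite{Su3}
conjectured:

\medskip
(1.2) $SK_1(A)=\{1\}$ whenever the centre of $A$ has cohomological dimension at
most $3$ and characteristic not dividing $\ind(A)$.

\medskip
The conjecture holds for algebras of index $4$, by theorems of Rost and
Merkurjev (see \cite{Mer}). Soman \cite{So} proved it for tame algebras of
$\ell$-primary index over Henselian fields whose value group is not
$\ell$-divisible. Function fields of $p$-adic curves are a basic
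non-Henselian test case. Over such a field, Bhaskhar \cite{Bh} proved (1.2)
for algebras of prime exponent $\ell\neq p$, under a hypothesis on roots of
unity. Pei \cite{Pei} has recently treated the unitary analogue for exponent
$2$ and $p\neq2$. The main result of this paper removes the conditions on the
exponent and on roots of unity, and allows more general constant fields.

\begin{theo}\label{main}
Let $K$ be a complete discrete valued field with residue field $k$, and let
$\ell\neq\chr(k)$ be a prime with $\cd_\ell(k)\le1$. Let $F/K$ be an extension
of transcendence degree one. Then $SK_1(A)=\{1\}$ for every central simple
$F$-algebra $A$ whose index is a power of $\ell$.
\end{theo}

\begin{coro}\label{cor}
Let $K$ be a complete discrete valued field with residue field $k$, $F$ the
function field of a curve over $K$, and $A$ a central simple $F$-algebra.

{\rm(a)} If $k$ is finite of characteristic $p$, then $SK_1(A)$ is a
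$p$-group, and it is trivial unless $p^2\mid\ind(A)$.

{\rm(b)} If $k$ is a nonreal field of characteristic zero and $\cd(F)\le3$,
then $SK_1(A)=\{1\}$.
\end{coro}

We do not prove (1.2) for arbitrary fields, and our method says nothing about
the $p$-primary part in Corollary \ref{cor} (a).

\medskip
Our local argument resembles the method by which Chipchakov \cite{Ch} determines
index-exponent pairs over Henselian fields. It uses the theory of Jacob and
Wadsworth \cite{JW} to describe a division algebra by its value group and
residue field, and then simplifies the algebra by a totally ramified extension
of controlled degree. In Section 3 we apply the same theory to $K_2(D)$, where the
centre of $D$ is complete with value group $\mathbb Z^2$. We show that $K_2(D)$
is generated by symbols, up to an arbitrarily small error. A totally ramified
splitting field supplies the one generator that may be missing from the
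subfields of $D$.

This local result is used as follows. An element $g\in SL_1(A)$ is a product of
elementary matrices near every point of the analytic curve with function field
$F$. Each such product defines a polynomial path from $1$ to $g$, and two paths
differ by a loop, which represents an element of $K_2$. In Section 4 the result
of Section 3 allows us to factor this loop and glue the paths. Section 5 shows
that the resulting analytic path forces $g$ to be trivial in $SK_1(A)$.

Several tools are borrowed. The interpretation of $K_2$ by loops goes back to
Karoubi and Villamayor \cite{KV}. Lemma \ref{cartan} is a version with a
parameter of the factorization theorem of Harbater, Hartmann and Krashen
\cite{HHK}, and patching along circles of irrational radius is due to Mehmeti
\cite{Meh}. Lemma \ref{rigid} is a rigidity argument of the kind used by Suslin
in \cite{Su1}.

\medskip
We write ${}^ab=aba^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. The generators of the
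Steinberg group $St(R)$ are denoted by $x_{ij}(a)$, and the corresponding
elementary matrices by $e_{ij}(a)$. Matrices of different sizes are compared by
means of the standard embeddings $GL_q\subset GL_{q+1}$. Group homology has
integral coefficients unless others are indicated. Analytic spaces are those of
Berkovich \cite{Be}.

\section{Preliminaries}

Let $(E,v)$ be a Henselian field whose residue field $\widehat E$ has
characteristic different from $\ell$. Let $D$ be a central division $E$-algebra
whose degree $n$ is a power of $\ell$. The valuation extends uniquely to $D$.
Denote by $v(D)$ its value group, by $\widehat D$ its residue division ring, by
$Z$ the centre of $\widehat D$, and by $\hat a$ the residue class of a unit
$a$. Put $U=\{u\in D\colon v(u-1)>0\}$. We need the following known results. For
(a) and (b), see \cite{JW} and \cite[Ch.~8]{TW}; for (c), see
\cite[\S\S4--6]{JW} and \cite[(2.3), (2.4)]{Ch}; for (d), see \cite{Er} and
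\cite{HW}.

\medskip
(2.1) (a) $[D:E]=[\widehat D:\widehat E]\,[v(D):v(E)]$. The extension
$Z/\widehat E$ is Galois with an abelian group $G$. Conjugation induces a
surjection $v(D)\to G$, whose kernel $\Gamma_0$ contains $v(E)$. The algebra
$D$ contains an inertial extension $\widetilde Z$ of $E$ with residue field $Z$.

(b) The group $\Gamma_0/v(E)$ carries a nondegenerate alternating pairing. Its
order is $e^2$, where $n=e\,|G|\deg(\widehat D)$. When $\widehat D=Z$, the
pairing sends $(v(a),v(b))$ to the residue class of $[a,b]$.

(c) The Brauer class of $D$ is a sum of an inertial class, classes of cyclic
algebras $(L/E,\sigma,a)$ with $L/E$ inertial, and classes of symbol algebras.
These cyclic and symbol algebras have degrees dividing $n$.

(d) For a unit $a$ of $D$, the residue class of $\Nrd(a)$ is
$N_{Z/\widehat E}(\Nrd(\hat a))^e$. Moreover,
$SL_1(D)\cap U\subseteq[D^*,D^*]$.

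\medskip
We are mostly interested in fields satisfying the following condition:

\medskip
(2.2) $v(E)\cong\mathbb Z^2$ as an abstract group, and
$\cd_\ell(\widehat E)\le1$.

\medskip\noindent
In this case $v(D)\cong\mathbb Z^2$, and we fix an identification
$\Lambda^2v(D)=\mathbb Z$.

\begin{lemm}\label{pair}
Assume {\rm(2.2)}. Then $\widehat D=Z$, and the $G$-module $Z^*$ is
cohomologically trivial. There is a root of unity $\zeta\in\widehat E$ of order
$e$ such that
\[
N_{Z/\widehat E}\bigl(\widehat{[a,b]}\bigr)=\zeta^{\,v(a)\wedge v(b)}
\qquad(a,b\in D^*).
\]
\end{lemm}

\begin{proof}
Brauer groups of finite extensions of $\widehat E$ have no $\ell$-torsion.
Hence $\widehat D=Z$, and $H^2(H,Z^*)=0$ for each subgroup $H$ of the
$\ell$-group $G$. Also $H^1(H,Z^*)=0$, so $Z^*$ is cohomologically trivial
\cite[Ch.~IX]{S1}.

The norm is invariant under conjugation by $D^*$. Therefore the left side of
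the formula is bimultiplicative and alternating, and it equals $1$ when $a$ is
a unit. This proves the formula for some $\zeta\in\widehat E^*$.

Choose $X,Y\in D^*$ and $i,j>0$ so that $v(X)\wedge v(Y)=1$ and $iv(X),jv(Y)$
is a basis of $\Gamma_0$. Then $G=\langle\sigma\rangle\times\langle\tau\rangle$,
where $\sigma,\tau$ are induced by $X,Y$ and have orders $i,j$. Expanding the
commutator gives
\[
\widehat{[X^i,Y^j]}=\prod_{0\le i'<i,\ 0\le j'<j}
\sigma^{i'}\tau^{j'}\bigl(\widehat{[X,Y]}\bigr)=\zeta .
\]
By (2.1) (b), this element has order $e$.
\end{proof}

The next lemma is covered by (1.1) (c) and \cite{So}. We include the short
proof.

\begin{lemm}\label{local}
Assume that {\rm(2.2)} holds, or that $v(E)$ has rational rank one and
$\cd_\ell(\widehat E)\le2$. Then $SK_1(D)=\{1\}$.
\end{lemm}

\begin{proof}
An element $g\in SL_1(D)$ is a unit. By (2.1) (d), it suffices to show that
$\hat g$ is the residue class of a product of commutators.

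Under (2.2), we have $N_{Z/\widehat E}(\hat g)^e=1$. By Lemma \ref{pair}, we
may multiply $g$ by a commutator and assume that $N_{Z/\widehat E}(\hat g)=1$.
As $\widehat H^{-1}(G,Z^*)=0$, the element $\hat g$ is a product of elements
$\sigma(\hat c)\hat c^{-1}$. These are residue classes of commutators.

In the second case $v(D)/v(E)$ is cyclic. Hence $e=1$, and $G$ is generated by
the automorphism $\sigma$ induced by some $X\in D^*$. Hilbert's Theorem 90 gives
$\Nrd(\hat g)=\sigma(b)b^{-1}$ with $b\in Z^*$. By (1.1) (c), $b=\Nrd(\hat c)$
for a unit $c$ of $D$. The residue class of $g[X,c]^{-1}$ then lies in
$SL_1(\widehat D)$, which equals $[\widehat D^*,\widehat D^*]$ by (1.1) (c).
\end{proof}

For $a,b\in D^*$, define elements of $St(D)$ by
\begin{gather*}
w_{ij}(a)=x_{ij}(a)x_{ji}(-a^{-1})x_{ij}(a),\qquad
h_{ij}(a)=w_{ij}(a)w_{ij}(1)^{-1},\\
c(a,b)=[h_{12}(a),h_{13}(b)].
\end{gather*}
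When $a$ and $b$ commute, $c(a,b)$ is the Steinberg symbol $\{a,b\}$. Rehmann
\cite{Re} proved the following:

\medskip
(2.3) The subgroup $\mathcal U(D)$ of $St(D)$ generated by the $c(a,b)$ has the
defining relations $c(a,1-a)=1$ and
\[
c(aa',b)=c({}^aa',{}^ab)\,c(a,b),\qquad c(a,bb')=c(a,b)\,c({}^ba,{}^bb').
\]
The map $c(a,b)\mapsto[a,b]$ makes $\mathcal U(D)$ a central extension of
$[D^*,D^*]$ with kernel $K_2(D)$.

\medskip
The exterior square $P\wedge P$ of a group $P$ is generated by symbols
$a\wedge b$, subject to the two displayed relations and to $a\wedge a=1$. It has
the following properties (see \cite{Mi}, \cite{BrL} and \cite{Ga}):

\medskip
(2.4) (a) The kernel of the commutator map $P\wedge P\to P$ is central and is
naturally isomorphic to $H_2(P)$.

(b) If $N$ is normal in $P$, the map $P\wedge P\to(P/N)\wedge(P/N)$ is
surjective. Its kernel is generated by the elements $a\wedge u$, $a\in P$,
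$u\in N$. If $N$ is central, these elements therefore generate the kernel of
$H_2(P)\to H_2(P/N)$.

\section{The group $K_2(D)$ over complete fields with value group $\mathbb Z^2$}

We keep the notation of Section 2. Assume that (2.2) holds, that $v$ is
real-valued, and that $E$ is complete. Put
\[
U_\alpha=\{u\in D\colon v(u-1)\ge\alpha\}\quad(\alpha>0),\qquad
\Sigma=\{a\in D^*\colon -1\le v(a)\le1\}.
\]
Since $v(D)$ is dense in $\mathbb R$, every element of $D^*$ is a product of
elements of $\Sigma$.

An $E$-embedding of a finite separable field extension $M/E$ in a matrix
algebra $M_m(D)$ induces a homomorphism $K_2(M)\to K_2(M_m(D))=K_2(D)$. Let
$S(D)$ be the subgroup of $K_2(D)$ generated by the images of all these
homomorphisms.

\begin{prop}\label{ktwo}
Let $w\in K_2(D)$ and $\alpha>0$. Then $w=w'w''$, where $w'\in S(D)$ and $w''$
is a product of elements $c(a,u)^{\pm1}$ with $a\in\Sigma$, $u\in U_\alpha$.
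\end{prop}

\begin{proof}
Subfields of $D$ containing $E$ are separable over $E$, so $c(a,b)\in S(D)$
whenever $ab=ba$. For a maximal subfield $M$ of $D$, extension and restriction
of scalars give maps
\[
K_2(D)\to K_2(D\otimes_EM)\cong K_2(M)\to K_2(D).
\]
The last map is induced by $M\subset D$, and the composite is the $n$-th power
map. We obtain:

\medskip
(3.1) $S(D)$ contains $K_2(D)^n$ and all $c(a,b)$ with $ab=ba$.

\medskip
By (2.3), the rule $c(a,b)\mapsto v(a)\wedge v(b)$ defines a homomorphism
$\omega\colon\mathcal U(D)\to\mathbb Z$. Lemma \ref{pair} shows that
$\omega(K_2(D))\subseteq e\mathbb Z$. We claim:

\medskip
(3.2) There is $s\in S(D)$ with $\omega(s)=\pm e$.

\medskip
Choose $x,y\in E^*$ whose values form a basis of $v(E)$. Put $M=E(x',y')$, where
$x'^n=x$ and $y'^n=y$. This extension is separable and totally ramified of
degree $n^2$. In $M$, each element of $E^*$ is the product of a unit and an
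$n$-th power. By (2.1) (c), the class of $D\otimes_EM$ is therefore inertial, and
by (2.2) it is trivial. Thus $M$ embeds in $M_n(D)$. Let $s\in S(D)$ be the image
of $\{x',y'\}$.

Let $\iota\colon K_2(E)\to K_2(D)$ and $\varphi\colon K_2(D)\to K_2(E)$ be
induced by extension and restriction of scalars. The bimodule $D\otimes_ED$ is a
sum of $n^2$ copies of $D$, so $\iota\varphi$ is the $n^2$-th power map. The
space $D^n$ has dimension $n$ over $M$, so the projection formula gives
\[
\varphi(s)=N_{M/E}(\{x',y'\})^n=\{\pm x,\pm y\}^n .
\]
Consequently,
\[
n^2\omega(s)=\omega(\iota\varphi(s))=\pm n\,[v(D):v(E)]=\pm n\,e^2|G|=\pm n^2e,
\]
which proves (3.2).

We may now assume that $\omega(w)=0$. Write $w=\prod c(a_i,b_i)^{\pm1}$, and let
$\xi=\prod(a_i\wedge b_i)^{\pm1}$ be the corresponding element of
$D^*\wedge D^*$. Then $\xi\in H_2(D^*)$, and its image in
$H_2(v(D))=\Lambda^2v(D)$ is zero. Put $Q=D^*/U$. Our next claim is:

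\medskip
(3.3) There is a product $\xi_0$ of elements $(a\wedge b)^{\pm1}$, with
$a,b\in D^*$ commuting, that has the same image in $H_2(Q)$ as $\xi$.

\medskip
The group $Q$ is an extension of $v(D)$ by $Z^*$. The preimage $Q_0$ of
$\Gamma_0$ is a central extension of $\Gamma_0$ by $Z^*$. Let $J$ and $J_0$ be
the kernels of $H_2(Q)\to H_2(v(D))$ and $H_2(Q_0)\to H_2(\Gamma_0)$. By the
Hochschild--Serre spectral sequence, their quotients by the images of $H_2(Z^*)$
are naturally quotients of $H_1(v(D),Z^*)$ and $H_1(\Gamma_0,Z^*)$,
respectively. The cokernel of $H_1(\Gamma_0,Z^*)\to H_1(v(D),Z^*)$ is
$H_1(G,Z^*)$, which vanishes by Lemma \ref{pair}. Hence $J_0$ maps onto $J$.

By (2.4) (b), $J_0$ is generated by the classes $a\wedge b$ with $a\in Q_0$,
$b\in Z^*$. It remains to lift such a pair to commuting elements of $D^*$. The
centralizer $D_0$ of $\widetilde Z$ in $D$ has dimension $e^2$ over
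$\widetilde Z$ and residue field $Z$, and $v(D_0)\subseteq\Gamma_0$. Applying
(2.1) (a) to $D_0$ gives $v(D_0)=\Gamma_0$. Thus $D_0^*$ maps onto $Q_0$, and we
may lift $a$ to $D_0^*$ and $b$ to $\widetilde Z^*$. This proves (3.3).

We turn to the principal units. For $\beta>0$, let $\mathcal N_\beta$ be the
kernel of
\[
D^*\wedge D^*\to(D^*/U_\beta)\wedge(D^*/U_\beta).
\]
Take an $E$-basis $(d_i)$ of $D$. The map $(u_i)\mapsto\prod_i[d_i,u_i]$ takes
values in $SL_1(D)$. Its differential at $(1,\dots,1)$ is
$(y_i)\mapsto\sum_i(d_iy_id_i^{-1}-y_i)$. The image of this differential is the
span of the additive commutators of $D$, that is, the kernel of the reduced trace
$\Trd$. Since $E$ is complete, the implicit function theorem yields
$\beta\ge\alpha$ such that:

\medskip
(3.4) Every element of $SL_1(D)\cap U_\beta$ is the image of an element of
$\mathcal N_\alpha$ under the commutator map.

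\medskip
The group $U/U_\beta$ is the directed union of the groups $U_{\beta/m}/U_\beta$,
$m\ge1$. Each of these has a finite normal series with factors
$U_{j\beta/m}/U_{(j+1)\beta/m}$. The factors are modules over the valuation ring
of $E$, in which $\ell$ is invertible. Hence $H_i(U/U_\beta,\mathbb Z/n)=0$ for
$i>0$, and $H_2(D^*/U_\beta,\mathbb Z/n)\cong H_2(Q,\mathbb Z/n)$. By the
universal coefficient theorem, the map
\[
H_2(D^*/U_\beta)\otimes\mathbb Z/n\to H_2(Q)\otimes\mathbb Z/n
\]
is injective. By (3.3), the image of $\xi\xi_0^{-1}$ in $H_2(D^*/U_\beta)$ is
therefore an $n$-th power $\eta^n$.

Lift $\eta$ to $D^*\wedge D^*$. The commutator map sends the lift into
$SL_1(D)\cap U_\beta$. By (3.4), we may multiply the lift by an element of
$\mathcal N_\alpha$ so as to obtain $\xi_1\in H_2(D^*)$. As
$\mathcal N_\beta\subseteq\mathcal N_\alpha$, we get
\[
\xi\in\xi_0\,\xi_1^n\,\mathcal N_\alpha .
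\]
The set $\Sigma$ is stable under conjugation. By (2.4) (b) and the relation
$aa'\wedge u=({}^aa'\wedge{}^au)(a\wedge u)$, the group $\mathcal N_\alpha$ is
thus generated by the $a\wedge u$ with $a\in\Sigma$, $u\in U_\alpha$.

Finally, by (2.3) and (3.1), the rule $a\wedge b\mapsto c(a,b)$ defines a
homomorphism $D^*\wedge D^*\to\mathcal U(D)/S(D)$. It sends $\xi$ to the class of
$w$, and it kills $\xi_0$ and $\xi_1^n$. The proposition follows.
\end{proof}

\section{Factorization of loops}

Let $K$, $k$ and $\ell$ be as in Theorem \ref{main}. Let $\mathcal O$ be the
valuation ring of $K$ and $\pi$ a uniformizer. Fix a real number $r>0$ that is
not a rational power of $|\pi|$, and put
\[
\mathcal H=\Bigl\{\sum_{i\in\mathbb Z}c_iz^i\colon c_i\in K,\
|c_i|r^i\to0\text{ as }i\to\pm\infty\Bigr\}.
\]
With the norm $\max_i|c_i|r^i$, this is a complete field in which $\Phi=K(z)$ is
dense. Its residue field is $k$ and its value group is isomorphic to
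$\mathbb Z^2$. Thus Section 3 applies to all finite extensions of $\mathcal H$.

Let $\mathcal B_+$ and $\mathcal B_-$ be the subrings of series supported on
$i\ge0$ and on $i\le0$, and let $\Phi_\pm$ be their fraction fields. By
Weierstrass preparation, $\Phi_\pm=\Phi\cdot\mathcal B_\pm$. For a Banach ring
$B$, write $B\langle t\rangle$ for the ring of power series whose coefficients
tend to zero, with the Gauss norm. Put $T=\mathcal H\langle t\rangle$, and let
$T_\pm$ be the subring $\Phi\cdot\mathcal B_\pm\langle t\rangle$. Then:

\medskip
(4.1) $\Phi_\pm[t]\subset T_\pm$ and
$T_+\cap T_-=\Phi\otimes_KK\langle t\rangle$.

\medskip\noindent
Indeed, after multiplication by a nonzero polynomial in $z$, an element of
$T_+\cap T_-$ lies in
$\mathcal B_+\langle t\rangle\cap z^m\mathcal B_-\langle t\rangle$ for some $m$.
It then involves only the powers $z^0,\dots,z^m$.

In this section $F/\Phi$ is a finite separable extension, and $A$ is a central
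simple $F$-algebra of $\ell$-primary index. For a commutative $\Phi$-algebra
$R$, put $A_R=A\otimes_\Phi R$, and let $SL_q(A_R)$ be the kernel of
$\Nrd\colon GL_q(A_R)\to(F\otimes_\Phi R)^*$. Fix a $\Phi$-basis of $A$, and give
$M_q(A_T)$ the maximum norm on coordinates. Elements of $T$ can be evaluated at
$t=0$ and at $t=\pi$. We call $\lambda\in SL_q(A_T)$ a \emph{loop} if
$\lambda(0)=\lambda(\pi)=1$.

\begin{lemm}\label{cartan}
For each $q\ge2$ there is $\varepsilon_q>0$ such that every loop
$\lambda\in SL_q(A_T)$ with $\|\lambda-1\|<\varepsilon_q$ is a product
$\delta_+\delta_-$ of loops $\delta_\pm\in SL_q(A_{T_\pm})$.
\end{lemm}

\begin{proof}
The kernel of $\Trd$ on $M_q(A)$ is spanned by elements of square zero. One may
take the matrices with a single off-diagonal entry, together with the blocks
\[
\begin{pmatrix}ab&a\\-bab&-ba\end{pmatrix}\qquad(a,b\in A).
\]
Choose a $\Phi$-basis $\nu_1,\dots,\nu_d$ of this kernel with $\nu_i^2=0$, and a
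$\Phi$-linear map $\rho\colon M_q(A)\to\Phi^d$ sending it to the standard basis.
The polynomial map $\mu(a)=\prod_i(1+a_i\nu_i)$ takes values in $SL_q$.

Write $a\in T^d$ as $a_++a_-$, by separating the nonnegative and the negative
powers of $z$. Then $\|a_\pm\|\le\|a\|$, and
\[
\rho\bigl(\mu(a_+)\mu(a_-)-1\bigr)=a+\psi(a),
\]
where $\psi(a)$ is a polynomial in $a_+,a_-$ without terms of degree at most $1$.
On a small ball around $0$ we therefore have
$\|\psi(a)-\psi(a')\|\le\frac12\|a-a'\|$. If $\lambda$ is close enough to $1$,
the contraction principle gives $a$ in this ball with
\[
a+\psi(a)=\rho(\lambda-1),\qquad\|a\|=\|\rho(\lambda-1)\|.
\]

The polynomial map $u\mapsto(\rho(u),\Nrd(1+u)-1)$ has the invertible linear part
$(\rho,\Trd)$. It is therefore injective on a small ball in $M_q(A_T)$. It takes
the same value at $\lambda-1$ and at $\mu(a_+)\mu(a_-)-1$. Hence
$\lambda=\mu(a_+)\mu(a_-)$, provided that $\varepsilon_q$ is small enough.

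For $t_0\in\{0,\pi\}$ we have $a(t_0)+\psi(a(t_0))=0$, which forces $a(t_0)=0$.
Thus $\delta_\pm=\mu(a_\pm)$ are loops.
\end{proof}

By a \emph{word} over $A_R$ we mean an element of the free group on the symbols
$x_{ij}(a)$, $a\in A_R$. Its \emph{value} is its image under
$x_{ij}(a)\mapsto e_{ij}(a)$. Its \emph{path} is its image under
$x_{ij}(a)\mapsto e_{ij}(\pi^{-1}ta)$. The path lies in $SL_q(A_R[t])$ for some
$q$. It equals $1$ at $t=0$, and it equals the value of the word at $t=\pi$.

\begin{lemm}\label{approx}
Let $\lambda$ be the path of a word $W$ over $A_{\mathcal H}$ of value $1$, and
let $\varepsilon>0$. Then $\lambda=\lambda'\lambda''$, where:

{\rm(a)} for some $q\ge3$, $\lambda'$ is a limit in $SL_q(A_T)$ of loops
belonging to $SL_q(A[t])$;

{\rm(b)} $\lambda''\in SL_3(A_T)$ is a loop with $\|\lambda''-1\|<\varepsilon$.
\end{lemm}

\begin{proof}
Consider rings $R=\Phi[y_1,\dots,y_m,f^{-1}]$, where the $y_i$ are
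indeterminates and $f$ is a nonzero polynomial. Call a word over $A_{\mathcal H}$
\emph{movable} if it is the image of a word of value $1$ over some $A_R$, under a
$\Phi$-homomorphism $R\to\mathcal H$. Movable words form a group. Their paths
satisfy (a), because the images of the $y_i$ can be approximated by elements of
$\Phi$. We establish two facts about them.

\medskip
(4.2) A word that is trivial in $St(A_{\mathcal H})$ is movable.

\medskip\noindent
Such a word is a product of conjugates of Steinberg relators and their inverses.
Each relator depends on two arbitrary ring elements. It suffices to replace these
elements, and those occurring in the conjugating words, by independent generic
elements of $A$.

We have $F\otimes_\Phi\mathcal H=\prod_iE_i$, with $E_i/\mathcal H$ finite and
separable, and $A_{\mathcal H}=\prod_iM_{m_i}(D_i)$, with $D_i$ a central division
$E_i$-algebra of $\ell$-primary degree. Embed $D_i$, non-unitally, in
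$A_{\mathcal H}$ as a corner of the $i$-th factor. Words over $D_i$ then become
words over $A_{\mathcal H}$. By Morita invariance,
$K_2(A_{\mathcal H})=\prod_iK_2(D_i)$.

\medskip
(4.3) Every element of $S(D_i)$ is represented by a movable word.

\medskip\noindent
By Matsumoto's theorem, it is enough to treat the image of a symbol
$\{a,b\}\in K_2(M)$ under an embedding $M\to M_m(D_i)$. This embedding extends to
a unital homomorphism $M\times\mathcal H\to M_m(A_{\mathcal H})$, and our class is
the image of $\{(a,1),(b,1)\}$. The \'etale $\mathcal H$-algebra
$M\times\mathcal H$ is generated by one element. Hence the class has the form
$\{f_1(c),f_2(c)\}$, where $c\in M_m(A_{\mathcal H})$ and $f_1,f_2$ are
polynomials over $\mathcal H$.

Replace the coordinates of $c$ and the coefficients of $f_1,f_2$ by
indeterminates, and invert the norm of $f_1(c)f_2(c)$. This gives a ring $R$ as
above and two commuting units of $M_m(A_R)$. Their Steinberg symbol lies in
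$K_2(M_m(A_R))=K_2(A_R)$ and specializes to the given class. A word representing
it proves (4.3).

Let $(w_i)$ be the class of $W$ in $\prod_iK_2(D_i)$. For $a\in\Sigma\subset D_i$
and $u\in U_\alpha$, regard $c(a,u)$ as the word given by its definition in
Section 2. The path of $h_{12}(a)$ and its inverse are bounded uniformly in $a$.
The path of $h_{13}(u)$ tends to $1$ as $u\to1$. Hence the path of $c(a,u)$ tends
to $1$ as $\alpha\to\infty$, uniformly in $a$ and $u$. The Gauss norm on
$M_3(D_i[t])$ defined by the valuation of $D_i$ is ultrametric and
submultiplicative. So the same estimate holds for all products of such paths and
their inverses, whatever their length. This norm is equivalent to the one induced
by $\|\cdot\|$.

Take $\alpha$ large, and write $w_i=w_i'w_i''$ as in Proposition \ref{ktwo}. Then
$(w_i'')$ is represented by a word $W''$ of value $1$ whose path $\lambda''$
satisfies (b). The word $WW''^{-1}$ represents $(w_i')$. It is movable by (4.2)
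and (4.3), so its path $\lambda'$ satisfies (a).
\end{proof}

\begin{prop}\label{glue}
Suppose that $g\in SL_1(A)$ has trivial images in $K_1(A_{\Phi_+})$ and
$K_1(A_{\Phi_-})$. Then there are $q$ and
$\gamma\in M_q(A)\otimes_KK\langle t\rangle$ such that $\Nrd(\gamma)=1$,
$\gamma(0)=1$ and $\gamma(\pi)=g$.
\end{prop}

\begin{proof}
Choose words $W_\pm$ over $A_{\Phi_\pm}$ of value $g$, and let $\gamma_\pm$ be
their paths. Apply Lemma \ref{approx} to $W_+^{-1}W_-$ with
$\varepsilon=\varepsilon_3$. This gives
$\gamma_+^{-1}\gamma_-=\lambda'\lambda''$. By Lemma \ref{cartan},
$\lambda''=\delta_+\delta_-$ for loops $\delta_\pm$ over $T_\pm$.

Next choose a loop $\lambda_0\in SL_q(A[t])$ so close to $\lambda'$ that
\[
\|\delta_+^{-1}\lambda_0^{-1}\lambda'\delta_+-1\|<\varepsilon_q .
\]
Lemma \ref{cartan} yields
$\delta_+^{-1}\lambda_0^{-1}\lambda'\delta_+=\delta_+'\delta_-'$ for loops
$\delta_\pm'$ over $T_\pm$. Thus
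$\gamma_+^{-1}\gamma_-=(\lambda_0\delta_+\delta_+')(\delta_-'\delta_-)$, and we
may put
\[
\gamma=\gamma_+\lambda_0\delta_+\delta_+'=\gamma_-(\delta_-'\delta_-)^{-1}.
\]
The coordinates of $\gamma$ lie in $T_+\cap T_-$, so (4.1) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

In the next two lemmas, $K$, $k$ and $\ell$ are as in Theorem \ref{main}. The
field $F$ is the function field of a smooth projective geometrically connected
$K$-curve $C$, and $A$ is a central simple $F$-algebra whose index $N$ is a power
of $\ell$. We fix $g\in SL_1(A)$.

\begin{lemm}\label{rigid}
Suppose that there is $\gamma\in M_q(A)\otimes_KK\langle t\rangle$ with
$\Nrd(\gamma)=1$, $\gamma(0)=1$ and $\gamma(\pi)=g$. Then $g$ is trivial in
$SK_1(A)$.
\end{lemm}

\begin{proof}
Write
\[
\gamma=1+\pi^{-1}t(g-1)+t(t-\pi)\sum_{i=1}^m\theta_ib_i,
\]
with $b_i\in M_q(A)$ and $\theta_i\in K\langle t\rangle$. After rescaling the
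$b_i$, we may assume that $\theta_i\in\mathcal O[[t]]$. Expanded in a $K$-basis of
$F$, the condition $\Nrd(\gamma)=1$ becomes a finite system of polynomial
equations in the $\theta_i$ over $\mathcal O[t]$. By Artin's approximation theorem
\cite[Theorem 1.10]{Ar}, this system also has a solution in the Henselization of
$\mathcal O[t]$ at $(\pi,t)$.

The new solution is defined over a connected affine \'etale $\mathcal O[t]$-scheme
$Y$, which has a $k$-point above $(\pi,t)$. The sections $t=0$ and $t=\pi$ lift to
sections $y_0,y_1\in Y(\mathcal O)$ through this point. We obtain
$\gamma'\in M_q(A)\otimes_KK[Y_K]$ of reduced norm $1$, with $\gamma'(y_0)=1$ and
$\gamma'(y_1)=g$.

Let $\overline Y$ be a normal projective $\mathcal O$-scheme containing $Y$ as a
dense open subscheme. The Cartier divisor $y_1-y_0$ restricts to zero on the
special fibre $\overline Y_k$. Since $N$ is invertible in $\mathcal O$, Kummer
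theory and proper base change give
\[
{\rm Pic}(\overline Y)/N\hookrightarrow H^2(\overline Y,\mu_N)\cong
H^2(\overline Y_k,\mu_N).
\]
Hence the class of $y_1-y_0$ is divisible by $N$. On the regular curve
$\overline Y_K$ we can therefore write
\[
y_1-y_0=N\Theta+{\rm div}(f),
\]
with $\Theta$ supported in $Y_K$. In particular, $f$ is a unit at the points
outside $Y_K$.

Extend scalars to $F$. The curve $\overline Y_F$ is regular and integral, because
$F/K$ is a regular extension. Write $K$-groups additively. Quillen's localization
sequence \cite{Qu} for coherent $A$-modules on $\overline Y_F$, followed by
push-forward to ${\rm Spec}(F)$, shows that the composite
\[
K_2(A\otimes_FF(\overline Y_F))\xrightarrow{(\partial_y)}
\bigoplus_yK_1(A\otimes_FF(y))\xrightarrow{\ \sum{\rm tr}_y\ }K_1(A)
\]
is zero. Here $y$ runs over the closed points, and ${\rm tr}_y$ is the transfer.

Apply this to the product $[\gamma']\cdot[f]$. At $y\in Y_F$, its residue is
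${\rm ord}_y(f)[\gamma'(y)]$, up to a sign independent of $y$. At $y\notin Y_F$,
its residue is $\pm\partial_y[\gamma']\cdot[f(y)]$. This is zero, because
$[\gamma']$ is torsion by (1.1) (a), while $\partial_y[\gamma']$ lies in
$K_0(A\otimes_FF(y))\cong\mathbb Z$. Writing $\Theta_F=\sum n_yy$, we conclude
that
\[
[g]=[\gamma'(y_1)]-[\gamma'(y_0)]=N\sum_yn_y\,{\rm tr}_y[\gamma'(y)].
\]
Each $[\gamma'(y)]$ lies in $SK_1(A\otimes_FF(y))$, which is annihilated by $N$.
Hence $[g]=0$.
\end{proof}

\begin{lemm}\label{cover}
There are $z\in F$, with $F/K(z)$ finite and separable, and a radius $r$ as in
Section 4, such that $g$ has trivial images in $K_1(A_{\Phi_+})$ and
$K_1(A_{\Phi_-})$.
\end{lemm}

\begin{proof}
For a point $x$ of the compact analytic curve $C^{\rm an}$, let $E_x$ be the
fraction field of its local ring. This is a Henselian valued field containing $F$
\cite[Theorems 2.1.5, 2.3.3]{Be}.

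If $x$ comes from a closed point of $C$, the valuation is the order of vanishing.
It is discrete, and its residue field is finite over $K$, so has $\cd_\ell\le2$.
Otherwise the valuation extends that of $K$, and Abhyankar's inequality leaves two
cases. Either the value group has rational rank one and the residue field has
transcendence degree at most one over $k$, or the value group is isomorphic to
$\mathbb Z^2$ and the residue field is finite over $k$. Lemma \ref{local} applies
in every case, so $g$ is trivial in $K_1(A\otimes_FE_x)$.

It follows that $x$ has a connected strictly affinoid neighbourhood $V_x$ such
that $g$ is trivial in $K_1(A\otimes_F\Frac\mathcal O(V_x))$, where
$\mathcal O(V_x)$ is the ring of analytic functions on $V_x$. By compactness, we
can choose finitely many of these, say $V_j$, and strictly affinoid domains $V_j'$
in their topological interiors, such that the $V_j'$ cover $C^{\rm an}$.

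By Raynaud's theory \cite[\S4]{BoL}, there is a flat projective $\mathcal O$-model
$\mathcal X$ of $C$ for which $V_j'={\rm sp}^{-1}(X_j)$. Here the $X_j$ form an open
cover of the special fibre $\mathcal X_k$, and
${\rm sp}\colon C^{\rm an}\to\mathcal X_k$ is the specialization map. Choose a
finite set $\mathcal P$ of closed points such that the irreducible components of
$\mathcal X_k\setminus\mathcal P$ are disjoint and each lies in some $X_j$.

Fix a projective embedding of $\mathcal X$. By prime avoidance, there is a form
$s_0$ of positive degree that vanishes on $\mathcal P$ and has a finite set
$\mathcal P'$ of zeros on $\mathcal X_k$. There is also a form $s_1$ of positive
degree with no zero in $\mathcal P'$. After passing to powers, they have the same
degree. The ratios $s/s_1$, for forms $s$ of this degree, generate $F$ over $K$.
Replacing $s_0$ by some $s_0+\pi s$ if necessary, we may therefore assume that
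$z=s_0/s_1$ has nonzero differential. Then $F/K(z)$ is finite and separable, and
\[
\{|z|<1\}={\rm sp}^{-1}(\mathcal P').
\]

Put $C_+=\{|z|\le r\}$ and $C_-=\{|z|\ge r\}$, with $r<1$. The set $\{|z|<1\}$ is
the disjoint union of the open sets ${\rm sp}^{-1}(P)$, $P\in\mathcal P'$. Hence
each connected component of $C_+$ lies in some $V_j$.

The set $\{|z|\ge1\}$ is a finite disjoint union of compact sets, namely the
preimages of the components of $\mathcal X_k\setminus\mathcal P'$. Each of them
lies in some $V_j'$. They therefore have disjoint open neighbourhoods, each
contained in some $V_j$. By compactness, these neighbourhoods cover $C_-$ when $r$
is close to $1$. Choose such an $r$ that is not a rational power of $|\pi|$. Then
each connected component of $C_-$ also lies in some $V_j$.

The affinoid domain $C_\pm$ is the preimage, under the finite map $z$, of the disc
with ring of functions $\mathcal B_\pm$. Thus $F\otimes_\Phi\Phi_\pm$ is the
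product of the fields $\Frac\mathcal O(C')$, taken over the connected components
$C'$ of $C_\pm$. Each of these fields contains some $\Frac\mathcal O(V_j)$, which
proves the lemma.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.}
We may assume that $A$ is a division algebra. Let $g\in SL_1(A)$. Both $A$ and $g$
are defined over a finitely generated extension of $K$ of transcendence degree
one, so we may assume that $F/K$ is finitely generated. By (1.1) (a), we may make
a finite purely inseparable extension of $K$ and $F$, since $\ell\ne\chr(K)$. We
may then replace $K$ by its algebraic closure in $F$. These changes preserve the
hypotheses, and they reduce the theorem to the case of a smooth projective
geometrically connected curve.

Choose $z$ and $r$ by Lemma \ref{cover}. Proposition \ref{glue} gives an analytic
path from $1$ to $g$, and Lemma \ref{rigid} shows that $g$ is trivial in
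$SK_1(A)$. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor}.}
Part (a) follows from Theorem \ref{main} and (1.1) (a), (b). In case (b), a closed
point of the curve and the valuation of $K$ define a valuation of $F$ with value
group $\mathbb Z^2$, whose residue field $k'$ is finite over $k$. Hence
$\cd_\ell(k')+2\le\cd_\ell(F)\le3$ for every prime $\ell$. As $k$ is nonreal,
$\cd_\ell(k)=\cd_\ell(k')\le1$ (see \cite[Ch.~II, \S4]{S2}). Theorem \ref{main}
therefore applies to all primary components of $A$. \qed

\medskip
\emph{Conclusion.} Let $F$ be the function field of a $p$-adic curve, and $D$ a
central division $F$-algebra of degree not divisible by $p^2$. Then every element
of $D$ of reduced norm $1$ is a product of commutators. Equivalently, $SL_q(D)$ is
generated by elementary matrices for $q\ge2$, so the Kneser--Tits problem has an
affirmative answer for these groups. By Voskresenskii's theorem \cite[Ch.~6]{Vo},
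$R$-equivalence on $SL_1(D)$ is trivial. The case of degree divisible by $p^2$ is
not settled here: the proofs of Lemma \ref{local} and Proposition \ref{ktwo} use
tameness in an essential way.

\end{document}
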